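# Finite Type Field Theories and the Universality of the Rozansky-Witten Construction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the three-dimensional topological field theories on connected cobordisms that have finite-dimensional complex state spaces, are of finite type with respect to Borromean surgery, and represent Dehn twists by unipotent operators. All of them come from the Rozansky-Witten construction: they form blocks, each equivalent to the category of $\mathrm{Sp}_{2N}$-equivariant modules over an explicit finite-dimensional algebra. We also determine which of them are defined on closed surfaces. Over the complex numbers, this gives the extension theory for homological field theories that Kerler asked for, and a characteristic zero version of his field theory for the Casson invariant.

## 1 Introduction and summary

Quantum invariants of three-manifolds come in two kinds. The Reshetikhin-Turaev invariants belong to field theories with finite-dimensional state spaces. Finite type invariants, such as the Casson invariant, are governed by the Le-Murakami-Ohtsuki invariant [LMO], whose functorial versions [MO, CHM] take values in spaces of diagrams.

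The simplest field theory that is both finite-dimensional and of finite type is the theory $\Sigma\mapsto\Lambda^*H_1(\Sigma)$ of Frohman and Nicas [FN]. Its irreducible summands $Z^{(k)}$ assign to a surface of genus $g$ the primitive part of $\Lambda^{g-k+1}H_1$ [Ke2]. Kerler discovered that the Fibonacci theory reduces modulo 5 to an extension of two such pieces, with $k=1$ and $k=4$, and that its next order sees the Casson invariant [Ke1]. He asked how homological field theories can be extended by one another, how such extensions are classified, and whether the field theory for the Casson invariant lifts to characteristic zero; see [Ke1] and his problems in [Oh, Chapter 8].

In this article, we answer these questions over $\mathbb C$, for iterated extensions of any length. We do not treat integral forms or reductions modulo $p$.

We need some terminology. A *field theory* is a functor $Z$ to finite-dimensional complex vector spaces from the category of connected cobordisms, with signature defect, between surfaces with one boundary component. It is *of finite type* if, for some $d$, it annihilates all alternating sums over $d$ disjoint Borromean surgeries. It is *homological* if one can take $d=1$. It is *unipotent* if non-separating Dehn twists act unipotently. The unipotent homological theories correspond to Kerler's strictly homological ones.

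*The classification.* Let $R$ be the generic cubic form on the symplectic space $\mathbb C^{2N}$, with *anticommuting* coefficients. Let $\mathcal O_N$ be the algebra generated by these coefficients subject to $\{R,R\}=0$:
$$\mathcal O_N=\Lambda^*\big((S^3\mathbb C^{2N})^*\big)\big/\big((S^4\mathbb C^{2N})^*\big).$$
The relations are embedded in degree two by the transpose of the Poisson bracket.

**Theorem 5.2.** *Every unipotent field theory of finite type is canonically a direct sum of theories of type $(N,\zeta)$, where $N\ge0$ and $\zeta^2=(-1)^N$. The theories of a given type form a category equivalent to that of $\mathrm{Sp}_{2N}$-equivariant $\mathcal O_N$-modules with finite multiplicities. The module $M$ corresponds to a theory with state spaces*
$$Z_M(g)=\big(M\otimes(\Lambda^*\mathbb C^{2N})^{\otimes g}\big)^{\mathrm{Sp}_{2N}} .$$

No monoidality is assumed. The symplectic space and the cubic form are forced by the topology.

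*Closed surfaces and the Casson invariant.* Theorem 6.1 gives a linear condition on $M$ that decides whether $Z_M$ is defined on closed surfaces. Corollary 6.2 computes all extensions between irreducible theories. For $N=1$, the free module gives a field theory on closed surfaces with layers $Z^{(1)},Z^{(4)},Z^{(1)}$ that computes the Casson invariant. It is a direct summand of every theory of its type that distinguishes two integral homology spheres (Corollary 6.3).

*Relation to earlier work.* The passage from an odd cubic form to three-manifold invariants is due to Rozansky-Witten [RW], Kontsevich [Ko] and Kapranov [Ka]; see also [HT]. The use of a Drinfeld associator in this setting follows Roberts-Willerton [RoW]. The passage from a Hopf algebra to a field theory is that of Kerler-Lyubashenko [KL]. The homological case is parallel to results of Donaldson [Do] and Neretin [Ne], and we prove it in the form we need. Our contribution is the converse to these constructions: they produce all unipotent theories of finite type, and all morphisms between them.

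## 2 Preliminaries on cobordisms and Borromean surgery

*2.1 The cobordism category.* We write $\mathsf{Cob}$ for the braided monoidal category denoted $3\mathrm{Cob}^\sigma$ in [BD], and $\mathcal C$ for its $\mathbb C$-linearization. The object $g\ge0$ is the surface of genus $g$ with one boundary component. Surgery on a $+1$-framed unknot gives an invertible $z\in\mathrm{End}(0)$ that shifts the signature defect. Every endomorphism of $0$ acts naturally on every field theory.

The object $1$ is a Hopf algebra with product $\mu$, unit $u$, coproduct $\Delta$, counit $\varepsilon$ and a non-degenerate Hopf pairing $\omega$. The exterior of an $n$-component bottom tangle is a morphism $0\to n$ [Ha2]. Here $u$ is the trivial arc, while $\Delta$, $\mu$ and $\varepsilon$ double, join and delete components. The pairing $\omega$ turns the meridians of two components into a Hopf link. We have $\varepsilon u=\mathrm{id}_0$. On each handle, $a$ denotes the curve compressed by $u$ and $b$ the curve compressed by $\varepsilon$.

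For a simple closed curve $\gamma$, let $\tau_\gamma$ be $z$ times surgery on $\gamma$ with framing $-1$. This lift of the Dehn twist is absorbed by any cobordism in which $\gamma$ bounds a disk. Let $\Gamma_g$ be the group generated by the $\tau_\gamma$ with $\gamma$ non-separating. A field theory is *unipotent* if these generators act unipotently.

For $g\geq 3$, the group $\Gamma_g$ is perfect and contains $z^4$; this follows from the lantern and chain relations [MR, GM]. By the existence of Heegaard splittings, every morphism $g\to h$ can be written, for all large $n$, as
$$z^m\,(\mathrm{id}_h\otimes\varepsilon^{\otimes(n-h)})\circ f\circ(\mathrm{id}_g\otimes u^{\otimes(n-g)}),\qquad f\in\Gamma_n. \tag{2.1}$$

*2.2 A reminder on clasper calculus.* Let $y\in\mathcal C(0,3)$ be the Borromean bottom tangle minus $u^{\otimes3}$. Set
$$\mathcal I^d(g,h)=\{f\circ(\mathrm{id}_g\otimes y^{\otimes d})\mid f\in\mathcal C(g+3d,h)\}.$$
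This is the span of the alternating sums over surgeries on $d$ disjoint $Y$-graphs. Both composition and monoidal product send $\mathcal I^d\times\mathcal I^e$ to $\mathcal I^{d+e}$. A field theory is *of finite type* if it annihilates some $\mathcal I^d$, and *homological* if it annihilates $\mathcal I=\mathcal I^1$.

Let $\psi_i$ be $\mu\Delta$ on the $i$-th handle, and let $c_i$ braid the handles $i$ and $i+1$. Put
$$j=\big(1+c_1c_2+(c_1c_2)^2\big)\circ(\mathrm{id}_2\otimes\omega\otimes\mathrm{id}_2)\in\mathcal C(6,4).$$

**Lemma 2.1.** *We have*
$$(\psi_i-2)y\in\mathcal I^2,\qquad(c_i+1)y\in\mathcal I^2,\qquad j(y\otimes y)\in\mathcal I^3,\qquad(c_{3,3}-1)(y\otimes y)=0,$$
*where $c_{3,3}$ is the braiding of $3$ with $3$. Every lift of an element of the Torelli group is congruent to a power of $z$ modulo $\mathcal I$.*

*Proof.* The first three statements are the leaf cutting, AS and IHX relations [GGP, Section 4], [Ha1]. For the first, note that $\Delta$ makes a leaf encircle two strands, and each half of the cut leaf gives $y$ after applying $\mu$. The fourth statement is naturality of the braiding.

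The last statement holds because homology cylinders are obtained from the trivial cylinder by Borromean surgeries [Ha1, MM]. Such a surgery does not change the signature of a surgery presentation, so all these relations remain valid with signature defects. ∎

*2.3 Two facts from representation theory.*

* **Superrigidity** [BMS, §16], [Ma]. For $g\ge2$, a finite-dimensional complex representation of $\mathrm{Sp}_{2g}(\mathbb Z)$ is the product of a rational representation and a commuting one with finite image. It is therefore rational if transvections act unipotently.
* **Skew Howe duality** [Ho, Section 3.8]. On $\Lambda^*(\mathbb C^{2N}\otimes\mathbb C^g)$, the multiplications and contractions by the quadratic $\mathrm{Sp}_{2N}$-invariants generate an action of $\mathfrak{sp}_{2g}$. This action generates the commutant of $\mathrm{Sp}_{2N}$. The highest weights of $\mathfrak{sp}_{2g}$ that occur are exactly those with all entries at most $N$.

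## 3 The universal Rozansky-Witten field theory

*3.1 A metric Lie algebra.* Fix $N$, and write $G=\mathrm{Sp}_{2N}(\mathbb C)$ and $\mathcal O=\mathcal O_N=\bigoplus_d\mathcal O^d$. Let $\mathcal S$ be the symmetric category of finite-dimensional rational $G$-modules, with Koszul signs for the parity defined by $-1\in G$.

The standard module $V$ is odd, so its symplectic form is a symmetric pairing in $\mathcal S$. We write $\mathrm{Sym}$ and $\mathrm{Alt}$ for powers formed in $\mathcal S$. Thus
$$S:=\mathrm{Sym}\,V=\Lambda^*\mathbb C^{2N},\qquad \mathrm{Alt}^3V=S^3\mathbb C^{2N},\qquad\mathcal O^1=(\mathrm{Alt}^3V)^*.$$
The canonical element $R\in\mathcal O^1\otimes\mathrm{Alt}^3V$ defines a bracket on $\mathfrak g=\mathcal O\otimes V$. The relations of $\mathcal O$ are exactly its Jacobi identity. Hence $\mathfrak g$ is a metric Lie algebra over $\mathcal O$ in $\mathcal S$.

**Lemma 3.1.** $\mathrm{Hom}_G(V,\mathcal O)=0$.

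*Proof.* By the first fundamental theorem of invariant theory, this space is spanned by contractions of copies of $R$ along trivalent graphs with one leg. Deleting the vertex next to the leg writes such a contraction as $x\mapsto\mathrm{tr}(\mathrm{ad}_xA)$, where $A$ is an endomorphism of the adjoint module. We have $[x,Ax']=A[x,x']=[Ax,x']$. The trace is therefore $\mathrm{tr}(\mathrm{ad}_{Ax})$, which vanishes because $\mathfrak g$ is metric. ∎

*3.2 The field theory.* Symmetrization identifies the enveloping algebra $U$ of $\mathfrak g$ with $\mathcal O\otimes S$. It is finite-dimensional and graded, with $V$ and $\mathcal O^1$ in degree one. The Casimir tensor $t\in\mathfrak g\otimes\mathfrak g$ has degree two, so all power series in copies of $t$ terminate.

Let $\mathcal D$ be the category of $\mathfrak g$-modules in $\mathcal S$ that are projective over $\mathcal O$. A Drinfeld associator makes $\mathcal D$ a ribbon category with double braiding $e^t$ [Dr, Ca]. Idempotents split in $\mathcal D$. We regard $U$ as an object through the adjoint action.

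**Proposition 3.2.** *There are two braided monoidal functors $F:\mathsf{Cob}\to\mathcal D$ with $F(1)=U$ whose values on $z$ differ by a sign.*

*Proof.* We use the presentation of $\mathsf{Cob}$ from [BP], in the form of [BD]. A braided monoidal functor is determined by a braided ribbon Hopf algebra with copairing $w$, together with antipode-invariant integrals $\lambda:U\to\mathbf 1$ and $\Lambda:\mathbf 1\to U$ such that
$$\lambda\Lambda=1,\qquad(\lambda\otimes\mathrm{id})w=\Lambda.$$

Morphisms $Y\to U$ correspond to families $Y\otimes X\to X$ that are natural in $X$ and compatible with tensoring $X$ by objects of $\mathcal S$. To see this, evaluate on $1$ in the regular module, and use that each $X$ is a quotient of an induced module. So $U$ is the end of $X\otimes X^*$ relative to $\mathcal S$.

The usual construction [KL, BD] now gives $U$ its Hopf structure, ribbon element and copairing. The axioms that do not involve integrals are isotopies of tangles, and their verification uses only this universal property. The same holds for the fact that the square of the antipode is the twist of $U$ or its inverse.

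Modulo $\mathcal O^{>0}$, the Lie algebra is abelian and the associator is trivial. Then $U$ becomes $S$ with its standard Hopf structure and $w=e^{\pm t}$. This copairing is non-degenerate, and so is $w$ by Nakayama's Lemma.

A Hopf algebra with invertible antipode in a rigid braided category with split idempotents has a universal left integral $U\to L$, with $L$ invertible [BKLT]. Ours reduces to the Berezin integral, so $L=\mathcal O$ as an equivariant $\mathcal O$-module. By Lemma 3.1, $\mathfrak g$ acts trivially on $L$. We obtain $\lambda:U\to\mathbf 1$.

The failure of $\lambda$ to be a right integral is a group-like element $\alpha:\mathbf 1\to U$. It reduces to $1$. The term of lowest $\mathcal O$-degree in $\alpha-1$ is primitive, so it lies in $(\mathcal O\otimes V)^G=0$. Thus $\lambda$ is two-sided. The antipode multiplies it by some $s\in\mathcal O^G$ with $s^2=1$ and $s\equiv1$ modulo $\mathcal O^{>0}$. Hence $s=1$.

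By non-degeneracy, $\Lambda:=(\lambda\otimes\mathrm{id})w$ is an antipode-invariant integral. Reduction shows that $\lambda\Lambda$ is a unit of the finite-dimensional local algebra $\mathcal O^G$. We can therefore rescale $\lambda$ in exactly two ways, differing by a sign, to achieve $\lambda\Lambda=1$. Since $F(z)$ is linear in $\lambda$, the claim follows. ∎

Let $F_0$ be the reduction of $F$ modulo $\mathcal O^{>0}$, so that $F_0(g)=S^{\otimes g}$.

**Lemma 3.3.** *The field theory $F_0$ is unipotent and homological. Moreover, $F(y)\equiv\kappa R$ modulo $\mathcal O^{\ge2}$ for some $\kappa\in\mathbb C^\times$. In particular, $F$ is unipotent and of finite type.*

*Proof.* The twist $\tau_b$ acts by multiplication with the ribbon element or its inverse, which is unipotent. The value of $F_0$ on a bottom tangle depends only on its linking matrix. Hence $F_0(y)=0$, and $F(\mathcal I^d)$ has coefficients in $\mathcal O^{\ge d}$.

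The operator $F_0(\mu\Delta)$ acts by $2^k$ on $\mathrm{Sym}^kV$. By Lemma 2.1, the part of $F(y)$ of $\mathcal O$-degree one therefore lies in $\mathcal O^1\otimes\mathrm{Alt}^3V$, so it has total degree four.

Now $F(y)$ is obtained by evaluating a difference of Kontsevich integrals, and a diagram with $n$ chords has total degree $2n$. That difference begins with $\pm[t_{12},t_{23}]$, whose value is a non-zero multiple of $R$. ∎

## 4 Homological field theories

Throughout this section, $Z$ is unipotent and homological.

**Lemma 4.1.** *The group $\Gamma_g$ acts on $Z(g)$ through a rational representation $\rho$ of $\mathrm{Sp}_{2g}(\mathbb C)$, and $Z(z)^4=1$.*

*Proof.* Let $g\ge3$, and let $K$ be the Zariski closure of $Z(\Gamma_g)$. It is connected and perfect. By Lemma 2.1, the action of $\Gamma_g$ on $\mathrm{Lie}\,K$ factors through $\mathrm{Sp}_{2g}(\mathbb Z)$, so it is rational by superrigidity.

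Thus $\mathrm{Lie}\,K$ is a perfect central extension of a quotient of $\mathfrak{sp}_{2g}$, and is itself such a quotient. We obtain $\rho:\mathrm{Sp}_{2g}(\mathbb C)\to K$ agreeing with $Z$ up to a homomorphism from $\Gamma_g$ to the center of $K$. That homomorphism is trivial because $\Gamma_g$ is perfect. Since $z^4\in\Gamma_g$, it acts trivially.

For $g<3$, use that $Z(g)$ is an equivariant retract of $Z(3)$. ∎

Set $\iota=Z(\mathrm{id}_g\otimes u)$ and $\pi=Z(\mathrm{id}_g\otimes\varepsilon)$. These maps are $\mathrm{Sp}_{2g}$-equivariant, and $\pi\iota=1$. Each handle has a torus $a\mapsto sa$, $b\mapsto s^{-1}b$. Let $p_N$ be the projection to weight $N$ for the torus of the last handle. Finally, fix $f\in\Gamma_1$ with $f_*a=2a+b$, and put $\ell=\varepsilon fu\in\mathrm{End}(0)$.

**Definition 4.2.** A field theory has *type $(N,\zeta)$* if $\ell-2^N$ and $z-\zeta$ act nilpotently on each state space.

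**Proposition 4.3.** *The theory $Z$ is a direct sum of theories of type $(N,\zeta)$ with $N\ge0$. On a non-zero summand of this type:*

1. *all highest weights of $\rho$ have entries at most $N$;*
2. $\iota\pi=p_N$;
3. *$\zeta^k=(-1)^N$, for an integer $k$ that does not depend on $Z$.*

*Proof.* By Lemma 4.1, we may assume that $z$ acts by a fourth root of unity $\zeta$.

Twists and slides of the added handles fix $\mathrm{id}_g\otimes u^{\otimes n}$ up to powers of $z$. The image of $\iota^n$ is therefore fixed by the identity component of the Zariski closure of their action on homology. For $n=1$, this group contains the unipotent radical of the stabilizer of the line $\mathbb Ca$. For $n=2$, it contains the subgroup $\mathrm{SL}_2\subset\mathrm{GL}_2$ mixing the two added handles. The same reasoning applies to $\pi^n$.

Write $\iota_N=p_N\iota$ and $\pi_N=\pi p_N$. Invariance under the torus of $\mathrm{SL}_2$ gives
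$$\iota_{N'}\iota_N=0,\qquad\pi_N\pi_{N'}=0\qquad\text{for }N\ne N'. \tag{4.1}$$

Consider $P_N=\pi p_N\iota$. On any finite collection of state spaces, $p_N$ is a linear combination of elements of $\Gamma_1$, by Zariski density. Hence $P_N$ is there a linear combination of endomorphisms of $0$, and so it is natural. We have $\sum_NP_N=1$. For $N\ne N'$, we have $P_{N'}P_N=\pi\pi\iota_{N'}\iota_N=0$. So $Z$ splits, and we may assume $P_N=1$.

Then $\iota_N$ is injective and $\pi_N$ is surjective. By (4.1), $\iota=\iota_N$ and $\pi=\pi_N$. In particular, $\iota$ sends a highest weight vector of weight $(m_1,\dots,m_g)$ to one of weight $(N,m_1,\dots,m_g)$. Dominance gives $N\ge0$ and (1). It also follows that $\ell$ acts by $2^N$.

Write the braiding $c$ of two handles as $z^k$ times an element of $\Gamma_2$. Let $v\in Z(g+1)$ have weight $N$ on the last handle. Then $\iota v$ has weight $(N,N)$ on the last two handles, so it is fixed by $\mathrm{SL}_2$ because of (1). On homology, $c$ is an element of $\mathrm{GL}_2$ of determinant $-1$. Therefore
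$$Z(\mathrm{id}\otimes c)\,\iota v=\zeta^k(-1)^N\iota v .$$
Taking $v\neq0$ in the image of $\iota$ and using $c(u\otimes u)=u\otimes u$ gives (3). For general $v$, the identity $(\mathrm{id}\otimes\varepsilon)c(\mathrm{id}\otimes u)=u\varepsilon$ now gives $\iota\pi v=\pi\iota v=v$. This proves (2). ∎

**Corollary 4.4.** *The map $F_0:\mathcal C(g,h)\to\mathrm{Hom}_G(S^{\otimes g},S^{\otimes h})$ is surjective. The types that occur are exactly the pairs $(N,\zeta)$ with $\zeta^2=(-1)^N$. Each is the type of one of the two functors $F_0$ for $N$.*

*Proof.* The twists about the curves $b_i$ and their band sums act by multiplication with exponentials of quadratic invariants. The logarithms of these twists span all multiplications by quadratic invariants. The mapping classes exchanging $a_i$ and $b_i$ act by Berezin-Fourier transforms, which turn multiplications into contractions. So the Lie algebra of Lemma 4.1 is the one of Howe duality.

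This proves surjectivity for $g=h$. The general case follows by composing with $\iota$ and $\pi$.

Both $\ell$ and $z$ act on $F_0$ by scalars, and the largest weight in $F_0(1)$ is $N$. Hence the two functors have types $(N,\pm\zeta)$ for some $\zeta$. For $N=1$, Proposition 4.3(3) gives $\zeta^k=(-\zeta)^k=-1$. Together with $\zeta^4=1$, this forces $k\equiv2$ modulo $4$. Condition (3) thus reads $\zeta^2=(-1)^N$, and both solutions are realized. ∎

**Proposition 4.5.** *If $Z$ and $F_0$ have the same type, then $Z$ annihilates the kernel of $F_0$ in $\mathcal C$.*

*Proof.* By (2.1), a given element of $\mathcal C(g,h)$ acts in both theories as $\pi^{n-h}\rho(x)\iota^{n-g}$, with the same $x\in\mathbb C[\Gamma_n]$. By Proposition 4.3(2), it vanishes exactly when $p'\rho(x)p=0$. Here $p$ and $p'$ project to weight $N$ on each of the last $n-g$ and $n-h$ handles, respectively.

This condition can be tested on each irreducible $\mathrm{Sp}_{2n}$-summand. By Proposition 4.3(1) and Howe duality, every irreducible summand of $Z(n)$ occurs in $F_0(n)$. ∎

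## 5 The main theorem on field theories of finite type

We first match the Borromean filtration with the grading of $\mathcal O$. Dualizing the presentation of $\mathcal O$ gives inclusions
$$(\mathcal O^d)^*\subset(\mathrm{Alt}^3V)^{\otimes d}\subset S^{\otimes3d}.$$

**Lemma 5.1.** *Let $f\in\mathcal C(g+3d,h)$.*

1. *The part of $\mathcal O$-degree $d$ in $F(f\circ(\mathrm{id}_g\otimes y^{\otimes d}))$ is $\kappa^d$ times the restriction of $F_0(f)$ to $S^{\otimes g}\otimes(\mathcal O^d)^*$.*
2. *If this restriction vanishes, then $f=f'+f''$ with $F_0(f')=0$ and $f''\circ(\mathrm{id}_g\otimes y^{\otimes d})\in\mathcal I^{d+1}$.*

*Proof.* The first statement follows from Lemma 3.3, because $R^{\otimes d}$ is the canonical element of $\mathcal O^d\otimes(\mathcal O^d)^*$.

For the second, let $r$ range over the morphisms $\psi_i-2$, $c_i+1$, $c_{3,3}-1$ and $j$. Each is applied to one triple of handles, or to two adjacent triples, of the object $3d$. By Lemma 2.1, $r\circ y^{\otimes d}\in\mathcal I^{d+1}$.

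The common kernel of the maps $F_0(r)$ is exactly $(\mathcal O^d)^*$. Indeed, the four families successively impose the following conditions:

* the maps $\psi_i-2$ cut out $V^{\otimes3d}$;
* the maps $c_i+1$ cut out $(\mathrm{Alt}^3V)^{\otimes d}$;
* the maps $c_{3,3}-1$ impose symmetry in the $d$ factors;
* the map $j$ imposes orthogonality to the Jacobi relations.

Since $\mathcal S$ is semisimple, a morphism vanishing on $S^{\otimes g}\otimes(\mathcal O^d)^*$ has the form $\sum_r\varphi_r\circ F_0(\mathrm{id}_g\otimes r)$. By Corollary 4.4, $\varphi_r=F_0(f_r)$ for suitable $f_r$. We take $f''=\sum_rf_r\circ(\mathrm{id}_g\otimes r)$ and $f'=f-f''$. ∎

Equivariant modules are understood to be rational as $G$-modules. Such a module has *finite multiplicities* if each irreducible $G$-module occurs in it finitely often.

**Theorem 5.2.** *Every unipotent field theory of finite type is canonically a direct sum of theories of type $(N,\zeta)$, where $N\ge0$ and $\zeta^2=(-1)^N$. For the functor $F$ of this type,*
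$$M\longmapsto Z_M=(M\otimes_{\mathcal O}F(-))^G$$
*is an equivalence from $G$-equivariant $\mathcal O$-modules with finite multiplicities to unipotent field theories of finite type that have type $(N,\zeta)$.*

*Proof.* The subfunctors $\mathcal I^dZ$ form a finite filtration of $Z$ with unipotent homological quotients. By Section 4, the joint generalized eigenspaces of the natural endomorphisms $\ell$ and $z$ give the asserted decomposition. Assume from now on that $Z$ has type $(N,\zeta)$.

Let $\mathcal E$ be the category with objects $g\ge0$ and morphisms
$$\mathcal E(g,h)=\mathrm{Hom}_{\mathcal O,G}(U^{\otimes g},U^{\otimes h})=\bigoplus_d\mathrm{Hom}_G\big(S^{\otimes g}\otimes(\mathcal O^d)^*,S^{\otimes h}\big).$$
By Corollary 4.4 and Lemma 5.1(1), every element of the $d$-th summand is the leading term of an element of $F(\mathcal I^d)$. Hence $F:\mathcal C\to\mathcal E$ is full.

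We claim that $Z$ factors through $\mathcal E$. Regard $F$ as a field theory by forgetting its additional structure. Let $\mathcal A$ be the quotient of $\mathcal C$ by the annihilator of $Z\oplus F$, and keep the notation $\mathcal I^d$ for the images in $\mathcal A$. It suffices to show that $F$ is faithful on $\mathcal A$.

The functor $\mathcal A(g,-)$ embeds in a finite sum of copies of $Z\oplus F$. Its quotient by $\mathcal I(g,-)$ is therefore a unipotent homological field theory of type $(N,\zeta)$. Applying Proposition 4.5 to the class of $\mathrm{id}_g$ in this quotient gives
$$\ker F_0\subset\mathcal I\quad\text{in }\mathcal A. \tag{5.1}$$

Now let $x\in\mathcal A(g,h)$ satisfy $F(x)=0$. By (5.1), $x\in\mathcal I$. Suppose that $x\in\mathcal I^d$, and write $x=f\circ(\mathrm{id}_g\otimes y^{\otimes d})$. Lemma 5.1 provides a decomposition $f=f'+f''$. We have $f'\in\mathcal I$ by (5.1), so both summands contribute elements of $\mathcal I^{d+1}$. By induction, $x$ lies in every $\mathcal I^d$. Since $Z\oplus F$ is of finite type, $x=0$. This proves the claim.

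Conversely, every finite-dimensional linear functor on $\mathcal E$ pulls back to a unipotent theory of finite type that has type $(N,\zeta)$, by Lemma 3.3. Since $F$ is full, the theories in question are exactly the finite-dimensional linear functors on $\mathcal E$, with the same natural transformations.

Finally, the duals of the $U^{\otimes g}$ are finitely generated projective equivariant $\mathcal O$-modules. They generate the category of equivariant modules, because every irreducible $G$-module occurs in some $V^{\otimes g}$. By Morita theory, $M\mapsto(M\otimes_{\mathcal O}-)^G$ is an equivalence from equivariant modules to linear functors on $\mathcal E$. The values are finite-dimensional exactly when $M$ has finite multiplicities. ∎

**Remark 5.3.** Since $\mathcal O$ is a quotient of an exterior algebra, a theory of type $(N,\zeta)$ as in Theorem 5.2 annihilates $\mathcal I^d$ for $d>\binom{2N+2}{3}$. So its value on the single lens space $\ell$ bounds its degree.

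## 6 Closed surfaces, extensions and the Casson invariant

*6.1 Descent to closed surfaces.* Capping off the boundary defines a full functor from $\mathsf{Cob}$ to the analogous category of closed connected surfaces. We say that a field theory *descends* if it factors through this functor.

The adjoint action of $\mathfrak g$ is a $G$-map $V\to\mathcal O^1\otimes\mathfrak{sp}_{2N}$. For an equivariant module $M$, it induces
$$D_M:V\otimes M\longrightarrow\mathcal O^1\otimes\mathfrak{sp}_{2N}\otimes M\longrightarrow\mathcal O^1\otimes M\longrightarrow M .$$

**Theorem 6.1.** *The field theory $Z_M$ descends if and only if $D_M=0$.*

*Proof.* We first show that a theory descends if every extended mapping class that caps off to the identity acts trivially. The converse is clear.

Two cobordisms with the same capping are the exteriors of two framed arcs from bottom to top. Make these arcs disjoint, and parallel near their ends, and choose a Heegaard splitting of the exterior of their union. The arcs are then parallel in each compression body. Hence the two cobordisms have splittings that differ only by a mapping class capping off to the identity.

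By the Birman exact sequence, these mapping classes are generated by the boundary twist and the conjugates of $\tau_b\tau_{b'}^{-1}$. Here $b$ lies on the last handle, and $b$, $b'$ and the boundary cobound a pair of pants. The boundary twist acts by the twist of $U^{\otimes g}$. After applying the structure map $U\to X\otimes X^*$ to the last factor, $\tau_b$ acts by the twist of $X^*$ and $\tau_{b'}$ by the twist of $U^{\otimes(g-1)}\otimes X$ [KL].

Let $\mathfrak g$ act on $M\otimes_{\mathcal O}U^{\otimes g}$ through the second factor. If it annihilates $Z_M(g)$, then the boundary twist is trivial there. The other two twists agree as well, because complementary Casimir operators agree on invariant tensors. So $Z_M$ descends if this holds for all $g$.

Conversely, suppose that $Z_M$ descends, and let $v\in Z_M(g)$. The boundary twist fixes $v$. Applying $\tau_b=\tau_{b'}$ to $v\otimes1\in Z_M(g+1)$ then gives $e^t(v\otimes x)=v\otimes x$ for all $x\in X$. Since $t$ is nilpotent, $t(v\otimes x)=0$. Taking $x=1$ in the regular module gives $\mathfrak gv=0$.

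It remains to compute this action. Symmetrization intertwines adjoint actions, so $V$ acts on $\mathcal O\otimes S^{\otimes g}$ through $V\to\mathcal O^1\otimes\mathfrak{sp}_{2N}$. On a $G$-invariant tensor in $M\otimes S^{\otimes g}$, the actions of $\mathfrak{sp}_{2N}$ on the two factors are opposite. Hence $V$ acts on $Z_M(g)$ by $-D_M\otimes\mathrm{id}$. As $g$ varies, the $M$-components of the invariant tensors span $M$. This proves the assertion. ∎

*6.2 Extensions.* An irreducible $G$-module $E$ is an $\mathcal O$-module on which $\mathcal O^{>0}$ acts by zero. The theories $Z_E$ are the irreducible ones of their type.

**Corollary 6.2.** *Irreducible unipotent homological field theories of different types have only split extensions. For theories of the same type $(N,\zeta)$,*
$$\mathrm{Ext}^1(Z_E,Z_{E'})\cong\mathrm{Hom}_{\mathrm{Sp}_{2N}}(S^3\mathbb C^{2N}\otimes E,E').$$
*On closed surfaces, the extension group is the subspace on which $D_M$ vanishes.*

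*Proof.* An extension of two such theories is unipotent and annihilates $\mathcal I^2$, so Theorem 5.2 applies. An extension $M$ of $E$ by $E'$ splits over $G$ and is determined by the action $\mathcal O^1\otimes E\to E'$. This action is arbitrary because the relations of $\mathcal O$ are quadratic. The last statement is Theorem 6.1. ∎

For $N=1$ and $\dim E=k$, the theory $Z_E$ is the Frohman-Nicas summand $Z^{(k)}$, up to the choice of $\zeta$. By the Clebsch-Gordan rule, $Z^{(k)}$ and $Z^{(k+3)}$ have a non-split extension in each direction, unique up to isomorphism. Both descend, because $\mathrm{Hom}_G(V\otimes E,E')=0$. They are the characteristic zero counterparts of the Johnson-Morita extensions in [Ke1].

*6.3 The Casson invariant.* We regard an integral homology sphere, punctured and with signature defect zero, as an endomorphism of $0$.

**Corollary 6.3.** *For $N=1$, the field theory $Z_{\mathcal O}$ descends to closed surfaces and has a filtration with layers $Z^{(1)},Z^{(4)},Z^{(1)}$. An integral homology sphere $X$ acts on $Z_{\mathcal O}(0)=\mathbb C[\theta]/(\theta^2)$ by $1+\beta(X)\theta$, where $\beta$ is a non-zero multiple of the Casson invariant.*

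*Every unipotent field theory of finite type that has type $(1,\zeta)$ and distinguishes two integral homology spheres contains $Z_{\mathcal O}$ as a direct summand.*

*Proof.* We have $\Lambda^2S^3\mathbb C^2=S^4\mathbb C^2\oplus\mathbb C$, and $\Lambda^3S^3\mathbb C^2$ is irreducible. Hence
$$\mathcal O=\mathbb C\oplus S^3\mathbb C^2\oplus\mathbb C\theta,$$
where $\theta$ is the full contraction of $R\otimes R$. This gives the layers. The map $D_{\mathcal O}$ vanishes on the two trivial summands. It vanishes on the middle one because $\mathrm{Hom}_G(V\otimes S^3\mathbb C^2,\mathbb C)=0$.

Every integral homology sphere is obtained from $S^3$ by Borromean surgeries, so $F(X)=1+\beta(X)\theta$. The invariant $\beta$ vanishes on $S^3$ and on alternating sums over three surgeries. Such an invariant is a multiple of the Casson invariant [GGP]. By Lemma 3.3, it is non-zero on $y\otimes y$ closed up with three copies of $\omega$.

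If $Z_M$ distinguishes two integral homology spheres, then $\theta m\ne0$ for some $m\in M^G$. The algebra $\mathcal O$ is Frobenius with socle $\mathbb C\theta$, so $m$ generates a copy of $\mathcal O$. This copy splits off, because $\mathcal O\cong\mathcal O^*$ is an injective equivariant module. ∎

## References

* [BMS] H. Bass, J. Milnor, J.-P. Serre. Solution of the congruence subgroup problem for $SL_n$ and $Sp_{2n}$. *Publ. Math. IHÉS* 33, 1967.
* [BD] A. Beliakova, M. De Renzi. Kerler-Lyubashenko functors on 4-dimensional 2-handlebodies. *Int. Math. Res. Not.*, 2024.
* [BKLT] Y. Bespalov, T. Kerler, V. Lyubashenko, V. Turaev. Integrals for braided Hopf algebras. *J. Pure Appl. Algebra* 148, 2000.
* [BP] I. Bobtcheva, R. Piergallini. On 4-dimensional 2-handlebodies and 3-manifolds. *J. Knot Theory Ramif.* 21, 2012.
* [Ca] P. Cartier. Construction combinatoire des invariants de Vassiliev-Kontsevich des nœuds. *C. R. Acad. Sci. Paris* 316, 1993.
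* [CHM] D. Cheptea, K. Habiro, G. Massuyeau. A functorial LMO invariant for Lagrangian cobordisms. *Geom. Topol.* 12, 2008.
* [Do] S. Donaldson. Topological field theories and formulae of Casson and Meng-Taubes. *Geom. Topol. Monogr.* 2, 1999.
* [Dr] V. Drinfeld. Quasi-Hopf algebras. *Leningrad Math. J.* 1, 1990.
* [FN] C. Frohman, A. Nicas. The Alexander polynomial via topological quantum field theory. *CMS Conf. Proc.* 12, 1991.
* [GGP] S. Garoufalidis, M. Goussarov, M. Polyak. Calculus of clovers and finite type invariants of 3-manifolds. *Geom. Topol.* 5, 2001.
* [GM] P. Gilmer, G. Masbaum. Maslov index, Lagrangians, mapping class groups and TQFT. *Forum Math.* 25, 2013.
* [HT] N. Habegger, G. Thompson. The universal perturbative quantum 3-manifold invariant, Rozansky-Witten invariants, and the generalized Casson invariant. arXiv:math/9911049.
* [Ha1] K. Habiro. Claspers and finite type invariants of links. *Geom. Topol.* 4, 2000.
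* [Ha2] K. Habiro. Bottom tangles and universal invariants. *Algebr. Geom. Topol.* 6, 2006.
* [Ho] R. Howe. Perspectives on invariant theory. *Israel Math. Conf. Proc.* 8, 1995.
* [Ka] M. Kapranov. Rozansky-Witten invariants via Atiyah classes. *Compositio Math.* 115, 1999.
* [Ke1] T. Kerler. $p$-Modular TQFT's and torsion. arXiv:math/0110007.
* [Ke2] T. Kerler. Homology TQFT's and the Alexander-Reidemeister invariant of 3-manifolds via Hopf algebras and skein theory. *Canad. J. Math.* 55, 2003.
* [KL] T. Kerler, V. Lyubashenko. *Non-Semisimple Topological Quantum Field Theories for 3-Manifolds with Corners.* Springer, 2001.
* [Ko] M. Kontsevich. Rozansky-Witten invariants via formal geometry. *Compositio Math.* 115, 1999.
* [LMO] T. Le, J. Murakami, T. Ohtsuki. On a universal perturbative invariant of 3-manifolds. *Topology* 37, 1998.
* [Ma] G. Margulis. *Discrete Subgroups of Semisimple Lie Groups.* Springer, 1991.
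* [MR] G. Masbaum, J. Roberts. On central extensions of mapping class groups. *Math. Ann.* 302, 1995.
* [MM] G. Massuyeau, J.-B. Meilhan. Characterization of $Y_2$-equivalence for homology cylinders. *J. Knot Theory Ramif.* 12, 2003.
* [MO] J. Murakami, T. Ohtsuki. Topological quantum field theory for the universal quantum invariant. *Comm. Math. Phys.* 188, 1997.
* [Ne] Yu. Neretin. *Categories of Symmetries and Infinite-Dimensional Groups.* Oxford University Press, 1996.
* [Oh] T. Ohtsuki (ed.). Problems on invariants of knots and 3-manifolds. *Geom. Topol. Monogr.* 4, 2002.
* [RoW] J. Roberts, S. Willerton. On the Rozansky-Witten weight systems. *Algebr. Geom. Topol.* 10, 2010.
* [RW] L. Rozansky, E. Witten. Hyper-Kähler geometry and invariants of three-manifolds. *Selecta Math.* 3, 1997.
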